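\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\su}{\mathfrak{su}(2)}
\title{Helicity and the stable 4-genus of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We bound the topological 4-genus of a knot from below in terms of a quartic form attached to each root of the Alexander polynomial on the unit circle. This yields real-valued additive refinements of the Levine-Tristram signatures, and determines the stable 4-genus of a family of alternating knots, with values of every odd denominator.
\end{abstract}
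\maketitle

\section{Introduction}
Let $g_t(K)$ and $g_s(K)$ be the least genus of a locally flat, respectively smooth, oriented surface in $B^4$ bounded by a knot $K\subset S^3$. We write connected sums additively. Livingston~\cite{stable} introduced the stable 4-genus
\[
\widehat{g}_t(K)=\lim_{n\to\infty}\frac1n\, g_t(nK)
\]
and its smooth counterpart $\widehat{g}_s(K)$. Freedman's theory provides upper bounds for $\widehat g_t$. For instance, Baader and Lewark~\cite{BL} showed that for a prime alternating knot, $\widehat g_t$ either equals the genus or falls short of it by at least $1/3$.

Lower bounds are scarce. The Levine-Tristram signatures $\sigma_\omega$ are additive, and satisfy $|\sigma_\omega|\leq 2g_t$ when $\omega\in S^1$ is not a root of the Alexander polynomial (see~\cite{powell}). They only give integral bounds. Casson-Gordon invariants show that $\widehat g_t$ need not be an integer~\cite{stable,iltgen}, but they do not define homomorphisms, and in those examples they only confine $\widehat g_t$ to an interval. This paper gives a lower bound of a different kind, which is located at the roots of the Alexander polynomial.

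Fix $\omega=e^{2i\theta}\neq 1$ and a closed real 1-form $\eta$ on $S^3\setminus K$ with period one on the meridian. Let $V$ be the first cohomology of the compactly supported complex forms on $S^3\setminus K$, with the differential $d_\omega=d+2i\theta\,\eta\wedge{}$. Its dimension $\nu_\omega(K)$ is the nullity of the Hermitian matrix whose signature is $\sigma_\omega(K)$. Our convention is that the positive trefoil has signature $-2$. If $d_\omega z=0$, then $\Omega_z=i\,z\wedge\bar z$ is a closed real 2-form on $S^3$. Write $\Omega_z=db$ and set
\[
H(z)=\int_{S^3}\eta\wedge\Omega_z,\qquad Q(z)=\int_{S^3}b\wedge\Omega_z .
\]
Thinking of $\Omega_z$ as a diffuse link, $H(z)$ is its linking number with $K$, and $Q(z)$ is its self-linking number, or \emph{helicity}~\cite{arnold}. Both descend to $V$. The function $H$ is Milnor's Hermitian form~\cite{milnor}, and $Q$ is a quartic form.

The \emph{index} $\ind P$ of a compact $S^1$-invariant set $P\subset V\setminus\{0\}$ is the least $k\geq0$ for which there is a continuous equivariant map $P\to\C^k\setminus\{0\}$. Here $S^1$ acts by scalar multiplication on both sides.

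\begin{theorem}\label{thm:main}
Let $K$ be any knot, let $c\in\R$, and let $D\subset V$ be a bounded open $S^1$-invariant neighbourhood of $0$. Then
\[
2g_t(K)\ \geq\ \nu_\omega(K)-\sigma_\omega(K)-2\ind\{x\in\partial D\mid Q(x)\geq cH(x)\}.
\]
\end{theorem}

The inequality $2g_t\geq\nu_\omega-\sigma_\omega$ is false in general, as the square knot shows. Theorem~\ref{thm:main} says that the helicity controls its failure.

For connected sums, the bound takes an additive form. Suppose that $\omega$ is a simple root of $\Delta_K$. Let $\sigma^-_\omega(K)$ and $\sigma^+_\omega(K)$ be the signatures just before and just after $\omega$, in the counterclockwise direction. Then $\sigma^\pm_\omega(K)=\sigma_\omega(K)\mp e$ with $e\in\{1,-1\}$. Since $V$ is a line, the \emph{slope}
\[
s=eH^2/Q\ \in\ (\R\setminus\{0\})\cup\{\infty\}
\]
is a constant. For a real parameter $\kappa>0$, define the \emph{weighted signature}
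\[
\sigma_{\omega,\kappa}(K)=(1-w)\,\sigma^-_\omega(K)+w\,\sigma^+_\omega(K),
\qquad
w=\begin{cases}s/\kappa&\text{if }0<s<\kappa,\\ 1&\text{otherwise.}\end{cases}
\]
If $\Delta_K(\omega)\neq0$, put $\sigma_{\omega,\kappa}(K)=\sigma_\omega(K)$.

\begin{theorem}\label{thm:additive}
Let $K=K_1+\dots+K_n$, and suppose that $\omega$ is not a multiple root of any $\Delta_{K_i}$. Then for all $\kappa>0$,
\[
\bigl|\sigma_{\omega,\kappa}(K_1)+\dots+\sigma_{\omega,\kappa}(K_n)\bigr|\ \leq\ 2\widehat g_t(K).
\]
\end{theorem}

In Section~\ref{sec:app} we deduce that there are homomorphisms on the topological concordance group, given by this formula and bounded by $2g_t$, which do not factor through algebraic concordance.

The new bound can be sharp where the signatures are not. By a theorem of Litherland (see~\cite{LVC}), the Levine-Tristram signatures determine the 4-genus of every linear combination of two torus knots $T_{2,k}$ and $T_{2,l}$. Combinations of four such knots behave differently.

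\begin{theorem}\label{thm:exact}
For odd $n\geq3$, the alternating knot
\[
L_n=2\,T_{2,3n}+(n-1)\,T_{2,6n-3}-T_{2,3}-T_{2,3n(2n-1)}
\]
satisfies $\displaystyle\widehat g_t(L_n)=\widehat g_s(L_n)=\frac{n+1}{2}-\frac1n$.
\end{theorem}

Even in the smooth category, these values are not detected by $\tau$, $\Upsilon$ or the Rasmussen invariant, all of which reduce to the classical signature on alternating knots. Our results do not decide whether the gap theorem of~\cite{BL} has a smooth analogue, nor whether $\widehat g_t$ vanishes only on torsion~\cite{stable}.

If a class in $V$ extends over the exterior of a surface in $B^4$, then $H$ and $Q$ vanish on it by Stokes' theorem. The difficulty is that duality alone does not force any class to extend. Instead, we view $H$ and $Q$ as the leading terms of the Chern-Simons functional at an abelian $SU(2)$-connection; the bifurcation of flat connections at such a point was studied by Frohman-Klassen and Herald~\cite{FK,herald}. We then count the ends of a moduli space, as Fintushel and Stern do for smooth manifolds~\cite{FS}. Since the curvature is arbitrarily small, the anti-self-duality equation can be replaced by a finite-dimensional equation that needs only Poincar\'e duality. The idea of keeping half of an isotropic system of equations is taken from Borisov and Joyce~\cite{BJ}. The weights $w$ were suggested by the invariant $\Upsilon$~\cite{OSS} and by the Chern-Simons filtration on singular instanton homology~\cite{DS}, but no Floer theory is used.

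\section{Proofs of the main theorems}
We begin with the formal properties of $H$ and $Q$. The proof of Theorem~\ref{thm:main} then rests on three further lemmas.

\begin{lemma}\label{lem:formal}
The functions $H$ and $Q$ are well defined on $V$. They are unchanged by reversing $K$, and change sign under mirroring. For a connected sum, $V$ is the direct sum of the spaces of the summands, and $H$ and $Q$ are the sums of their forms.
\end{lemma}
\begin{proof}
Changing $\eta$ or $\theta$ multiplies $z$ by a function of modulus one, which preserves $\Omega_z$. If $z$ varies in the direction $d_\omega h$, then $\Omega_z$ varies by $d\gamma$, where $\gamma=i(h\bar z-\bar hz)$. So $H$ is constant, and $Q$ varies by $2\int\gamma\wedge\Omega_z$. This vanishes because $z\wedge z=\bar z\wedge\bar z=0$. Reversing $K$ replaces $(\eta,z)$ by $(-\eta,\bar z)$, and mirroring reverses the orientation of $S^3$.

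The exterior of a connected sum contains the exteriors of the summands, lying in disjoint balls of $S^3$. By Mayer-Vietoris, they carry $V$. Primitives of the corresponding 2-forms can be chosen inside these balls, which gives the last claim.
\end{proof}

Let $\Sigma\subset B^4$ be a connected oriented locally flat surface of genus $g$ with boundary $K$, and abbreviate $\nu=\nu_\omega(K)$, $\sigma=\sigma_\omega(K)$. The surface has a tubular neighbourhood~\cite[Section~9.3]{FQ}. Its exterior $W$ is a compact topological 4-manifold with boundary
\[
Y=E\cup(\Sigma\times S^1),
\]
where $E$ is the exterior of $K$. We have $H_1(W)=\Z$, $b_2(W)=2g$ and $b_3(W)=0$, and the ordinary intersection form vanishes. The intersection form with complex coefficients twisted by $\omega$ has signature $\sigma$, also when $\omega$ is a root of $\Delta_K$~\cite{viro,CNT}. Choose the product structure so that $H_1(\Sigma\times\{1\})\to H_1(W)$ is zero. We may regard $\eta$ as a closed form on $Y$ that is pulled back from $S^1$ on $\Sigma\times S^1$.

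Triangulate $Y$ smoothly. Since $W$ has finite homotopy type~\cite{west}, there is a finite simplicial complex $X\supset Y$ that is homotopy equivalent to $W$ relative to $Y$. Order its vertices and fix a relative fundamental cycle. Forms and connections on $X$ are understood to be smooth on each simplex and compatible along faces, and $\int_X$ means integration over that cycle. The theorems of Stokes and de Rham and Chern-Weil theory hold in this setting (see e.g.~\cite{dupont}).

Identify $SU(2)$ with the unit quaternions, and give $\su=\R i\oplus\C j$ the Euclidean inner product. A connection $A=ai+\zeta j$ on the trivial bundle has curvature
\[
F_A=(da+i\zeta\wedge\bar\zeta)\,i+(d\zeta+2ia\wedge\zeta)\,j,
\]
and $\langle F_A\wedge F_A\rangle$ is the exterior derivative of the Chern-Simons form
\[
\mathrm{cs}(A)=a\wedge da+\mathrm{Re}\bigl((d\zeta+2ia\wedge\zeta)\wedge\bar\zeta\bigr).
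\]

We first write down a family of connections on $Y$. Represent the classes $x\in V$ by forms $z_x$ that depend linearly on $x$ and are supported in the interior of $E$. Choose primitives $b_x$ of $\Omega_{z_x}$ on $S^3$, depending linearly on $\Omega_{z_x}$. Near the tubular neighbourhood of $K$ they are closed, so we may take them there to be constant multiples of one form pulled back from $K$. Extend that form over $\Sigma$ and pull it back to $\Sigma\times S^1$. In this way $b_x$ becomes a form on $Y$, and by Stokes' theorem
\[
db_x=\Omega_{z_x}-H(x)\,\Pi,
\]
where $\Pi$ is a fixed 2-form pulled back from $\Sigma$ with $\int_Y\eta\wedge\Pi=1$.

Next, choose maps $\varphi_1,\dots,\varphi_{2g}\colon\Sigma\to\R/\Z$ that represent a basis of $H^1(\Sigma;\Z)$, and vanish near $\partial\Sigma$ and below the vertices of $Y$. For $(\tau,\alpha,x)\in\R\times\R^{2g}\times V$, set
\[
A(\tau,\alpha,x)=\Bigl((\theta+\tau)\eta+\sum_k\alpha_k\,d\varphi_k-b_x\Bigr)i+z_x\,j .
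\]
The holonomies along the edges of $Y$ depend on $\alpha$ only modulo $2\pi$. The curvature is $H(x)\Pi\,i+2i(\tau\eta-b_x)\wedge z_x\,j$. In every $C^k$-norm, it is bounded by a constant multiple of
\[
\beta=\bigl(H(x)^2+\tau^2|x|^2+|x|^6\bigr)^{1/2}.
\]
The two terms of the Chern-Simons form integrate to $Q(x)$ and $2\tau H(x)-2Q(x)$, respectively. Hence
\begin{equation}\tag{$\dagger$}\label{eq:cs}
f:=\int_Y\mathrm{cs}\bigl(A(\tau,\alpha,x)\bigr)=2\tau H(x)-Q(x).
\end{equation}

On the rest of $X$ we only record holonomies. Fix a maximal tree in the 1-skeleton of $X/Y$, and let $m$ be the number of edges of $X$ that lie neither in $Y$ nor in the tree. A point $u$ of the manifold
\[
\mathcal M=\R\times(\R/2\pi\Z)^{2g}\times V\times SU(2)^m
\]
assigns to each oriented edge $vv'$ of $X$ an element $u(vv')\in SU(2)$. This is the holonomy of $A(\tau,\alpha,x)$ for edges in $Y$, the identity for edges in the tree, and one of the last $m$ coordinates for the others. Conjugation by $e^{i\psi/2}$ defines an action of $e^{i\psi}\in S^1$ on $\mathcal M$. It is scalar multiplication on $V$, and it is free away from its fixed points.

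Call $u$ \emph{flat} if its holonomy around every triangle is trivial. Let $Z\subset\mathcal M$ be the compact set of flat points with $\tau=0$ and $x=0$. Since $H_1(X)=\Z$, there is exactly one flat fixed point $u_\tau$ for each value of $\tau$.

Let $C^k$ be the space of $\su$-valued functions on the $k$-simplices of $X$ not contained in $Y$. For $u$ near $Z$, define the curvature $r(u)\in C^2$, the coboundary $\delta_u\colon C^2\to C^3$ and a quadratic form $q_u$ on $C^2$ by
\begin{align*}
r(u)(v_0v_1v_2)&=\log\bigl(u(v_0v_1)u(v_1v_2)u(v_2v_0)\bigr),\\
(\delta_u\xi)(v_0v_1v_2v_3)&=\Ad_{u(v_0v_1)}\xi(v_1v_2v_3)-\xi(v_0v_2v_3)+\xi(v_0v_1v_3)-\xi(v_0v_1v_2),\\
q_u(\xi)&=\textstyle\sum\bigl\langle\xi(v_0v_1v_2),\Ad_{u(v_0v_2)}\xi(v_2v_3v_4)\bigr\rangle,
\end{align*}
where the sum runs over the fundamental cycle, with multiplicities. All three are smooth in $u$ and equivariant. For $u\in Z$, the form $q_u$ on $\ker\delta_u$ induces the intersection form on $H^2(X,Y)$, with coefficients in $\su$ twisted by $u$.

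\begin{lemma}\label{lem:bundle}
There are an invariant open and closed subset $Z_0\subset Z$ containing $u_0$, and a smooth equivariant family of subspaces $N_u\subset C^2$ for $u$ near $Z_0$, with the following properties.
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item For $u\in Z_0$, the form $q_u$ is negative definite on $N_u\cap\ker\delta_u$.
\item $\dim\mathcal M-\dim N_u^\perp=1+\nu-\sigma-2g$.
\item The fixed subspace of $N_{u_0}^\perp$ has dimension $m+2g$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $u\in Z$, let $p^\pm(u)$ be the largest dimension of a subspace of $\ker\delta_u$ on which $\pm q_u\geq0$. Both functions are upper semicontinuous, because Grassmannians are compact. We claim that their sum is constant.

Write $h^k$ for the dimensions of cohomology groups twisted by $u$. On $Y$, the coefficient system is the sum of a trivial real line and a complex line, and the latter is acyclic on $\Sigma\times S^1$ and on $\partial E$. So $h^0(Y)=1$ and $h^1(Y)=1+2g+2\nu$. By duality, the radical $R$ of the intersection form is the image of $H^1(Y)\to H^2(X,Y)$. The exact sequence of the pair and the Euler characteristic give, respectively,
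\begin{align*}
\dim R-h^1(X,Y)&=2g+2\nu+h^0(X)-h^1(X),\\
h^2(X,Y)-h^1(X,Y)&=6g-h^0(X)+h^1(X).
\end{align*}
The space of relative coboundaries in $C^2$ has dimension $3m-h^1(X,Y)$. Therefore
\[
p^++p^-=2\bigl(3m-h^1(X,Y)\bigr)+\dim R+h^2(X,Y)=6m+8g+2\nu,
\]
as claimed. It follows that $p^+$ is locally constant. At $u_0$ we have $p^+-p^-=2\sigma$, so $p^+(u_0)$ equals $p:=3m+4g+\nu+\sigma$. Let $Z_0=\{u\in Z\mid p^+(u)=p\}$.

Given $u\in Z_0$, take the sum of a maximal negative definite subspace of $\ker\delta_u$ and a complement of $\ker\delta_u$. It has codimension $p$, and the form $q_u-\Lambda|\delta_u(\cdot)|^2$ is negative definite on it for large $\Lambda$. This persists for nearby $u$ and larger $\Lambda$, so by compactness one $\Lambda$ serves for all $u\in Z_0$. The same form is non-negative on a subspace of dimension $p$. Thus it has exactly $p$ non-negative eigenvalues at every point of $Z_0$.

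Let $N_u$ be spanned by the eigenvectors for all but the $p$ largest eigenvalues. This is a smooth equivariant family near $Z_0$, and it satisfies (i) and (ii). The fixed subspace of $C^2$ consists of the ordinary real cochains, and $q_{u_0}$ vanishes on the real cocycles. So for large $\Lambda$, the fixed subspace of $N_{u_0}^\perp$ has the dimension of the space of real relative 2-cocycles, which is $m+2g$.
\end{proof}

The condition $r(u)\in N_u$ is our substitute for anti-self-duality. The next lemma is the corresponding energy inequality.

\begin{lemma}\label{lem:energy}
There is a constant $C>0$ such that all $u$ sufficiently close to $Z_0$ with $r(u)\in N_u$ satisfy
\[
f(u)+\frac1C\,|r(u)|^2\leq C\beta(u)^2.
\]
\end{lemma}
\begin{proof}
Otherwise there is a sequence $u^n\to u\in Z_0$ with $r(u^n)\in N_{u^n}$ and
\begin{equation}\tag{$\ddagger$}\label{eq:bad}
f(u^n)+\frac1n|r(u^n)|^2>n\beta(u^n)^2.
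\end{equation}
The numbers $\lambda_n=|r(u^n)|+\beta(u^n)$ tend to zero. They are positive, since $\beta=0$ implies $f=0$. Below, $O(\lambda_n)$ refers to every $C^k$-norm, and the coordinates $\alpha$ are taken in $[0,2\pi]^{2g}$.

We first extend the connection on $Y$ given by $u^n$ to a connection $A_n$ on an $SU(2)$-bundle over $X$, framed at the vertices, whose edge holonomies are $u^n$. We require each simplex to have a \emph{good} trivialisation, meaning one in which the connection form is $O(\lambda_n)$. On the simplices of $Y$, radial gauge is good, because the curvature is $O(\lambda_n)$. On the other edges, take any connection with the prescribed holonomy; a parallel trivialisation is good.

Now let $\Delta\not\subset Y$ be a simplex of dimension at least two whose proper faces have been treated. Choose auxiliary frames at its vertices by parallel transport along the edges from one vertex. The holonomy around every triangle is $1+O(\lambda_n)$. So, after multiplication by a constant, the good trivialisation of each proper face agrees with these frames up to $1+O(\lambda_n)$. We extend the frames over the skeleta of $\partial\Delta$, keeping the connection form $O(\lambda_n)$. Suppose this is done on the boundary of a proper face. There, our trivialisation differs from the good one of that face by a function whose derivative is $O(\lambda_n)$ and whose values at the vertices are $1+O(\lambda_n)$. Its logarithm is thus $O(\lambda_n)$, and we extend the logarithm over the face by a fixed linear extension operator. Once all of $\partial\Delta$ is trivialised, we glue in the trivial bundle over $\Delta$ and extend the connection form by a fixed linear operator as well. This completes the construction.

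The curvature $F_n$ of $A_n$ is $O(\lambda_n)$. By Chern-Weil theory, $\int_X\langle F_n\wedge F_n\rangle$ and $f(u^n)$ agree modulo $4\pi^2\Z$. Both tend to zero, so for large $n$,
\[
f(u^n)=\int_X\langle F_n\wedge F_n\rangle=O(\lambda_n^2).
\]
Now \eqref{eq:bad} implies $\beta(u^n)/\lambda_n\to0$. Passing to a subsequence, $r(u^n)/\lambda_n$ converges to a unit vector $\xi\in N_u$.

Normalise the good trivialisation of each simplex to match the original frame at its first vertex. The transition functions then converge to the constants that define the flat bundle of $u$. By Arzel\`a-Ascoli, we may assume that $A_n/\lambda_n$ converges smoothly on each simplex. So $F_n/\lambda_n$ converges to a closed 2-form $\phi$ with coefficients twisted by $u$. It vanishes on $Y$, because $\beta(u^n)/\lambda_n\to0$. The holonomy of $A_n$ around a triangle $\Delta$ is $1+\int_\Delta F_n+O(\lambda_n^2)$, whence $\int_\Delta\phi=\xi(\Delta)$. Thus $\xi$ is a cocycle that represents the class of $\phi$, and
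\[
\lim_{n\to\infty}\frac{f(u^n)}{\lambda_n^2}=\int_X\langle\phi\wedge\phi\rangle=q_u(\xi)<0
\]
by Lemma~\ref{lem:bundle}(i). But \eqref{eq:bad} gives $f(u^n)/\lambda_n^2>-1/n$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:parity}
Let $S^1$ act on a smooth manifold $U$, freely away from the fixed points. Let $\mathfrak s$ be a smooth equivariant section of an equivariant real vector bundle $\mathcal E\to U$ of rank $\dim U-2$. Suppose that exactly one zero $u$ of $\mathfrak s$ is a fixed point, that $\mathcal E_u$ is a sum of trivial and standard representations, and that $d\mathfrak s$ maps the fixed subspace of $T_uU$ isomorphically onto that of $\mathcal E_u$. Then the zero set of $\mathfrak s$ is not compact.
\end{lemma}
\begin{proof}
Assume that it is compact. The non-trivial summands of $T_uU$ and $\mathcal E_u$ are $\C^{l+1}$ and $\C^l$ for some $l$. In an equivariant chart at $u$, add to $\mathfrak s$ a small complex linear map $\C^{l+1}\to\C^l$, multiplied by an invariant cut-off function, so that $d\mathfrak s$ becomes surjective at $u$. This does not change $\mathfrak s$ on the fixed set. The other zeros lie in the free part, where $\mathfrak s$ descends to a section over the quotient manifold. A small compactly supported perturbation there makes $\mathfrak s$ transverse to zero. The zero set is now a closed surface on which $S^1$ acts freely, except for a single fixed point. Its quotient is a compact 1-manifold with one boundary point, which is impossible.
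\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P=\{x\in\partial D\mid Q(x)\geq cH(x)\}$, and suppose that $2g<\nu-\sigma-2\ind P$. Since Seifert matrices have even size, $\nu-\sigma$ is even. So we may write
\[
\nu-\sigma-2g=2k+2\qquad\text{with }k\geq\ind P.
\]
Extending, smoothing and averaging an equivariant map $P\to\C^k\setminus\{0\}$, we obtain a smooth equivariant map $\Phi\colon V\to\C^k$ without zeros on $P$.

Choose an invariant open neighbourhood $U$ of $Z_0$ with compact closure, such that $\overline U\cap Z=Z_0$ and Lemmas~\ref{lem:bundle} and~\ref{lem:energy} apply on $\overline U$. For small $\varepsilon>0$, consider the equations
\begin{equation}\tag{$*$}\label{eq:moduli}
r(u)\in N_u,\qquad 2\tau=c\varepsilon^2+CH(x),\qquad\Phi(x/\varepsilon)=0
\end{equation}
on the manifold $U_\varepsilon=\{u\in U\mid x/\varepsilon\in D\}$. They describe the zeros of an equivariant section of $N^\perp\oplus\R\oplus\C^k$. By Lemma~\ref{lem:bundle}(ii), this bundle has rank $\dim\mathcal M-2$.

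At a fixed point we have $x=0$, so $f=\beta=0$. By Lemma~\ref{lem:energy}, a fixed solution of \eqref{eq:moduli} is therefore flat. Thus $u_{c\varepsilon^2/2}$ is the only fixed solution. The condition on the derivative in Lemma~\ref{lem:parity} is open, so it suffices to check it at $u_0$. Both fixed subspaces have dimension $1+m+2g$, by Lemma~\ref{lem:bundle}(iii). Let $v$ be a fixed tangent vector with $dr(v)\in N_{u_0}$ and $d\tau(v)=0$. Then $dr(v)$ is a real relative cocycle, so $q_{u_0}$ vanishes on it, and $dr(v)=0$ by Lemma~\ref{lem:bundle}(i). Hence $v$ is a flat abelian deformation that preserves the holonomy of the meridian, and so $v=0$.

It remains to show that the solution set is compact for small $\varepsilon$, in contradiction to Lemma~\ref{lem:parity}. Let $u\in\overline U$ be a solution with $x/\varepsilon\in\overline D$. Then $x=O(\varepsilon)$ and $\tau=O(\varepsilon^2)$, so $\beta^2=H(x)^2+O(\varepsilon^6)$. By \eqref{eq:cs} and the second equation of \eqref{eq:moduli},
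\[
f=CH(x)^2+c\varepsilon^2H(x)-Q(x).
\]
The term $CH(x)^2$ cancels in Lemma~\ref{lem:energy}, leaving
\[
\varepsilon^4\,(cH-Q)(x/\varepsilon)+\frac1C\,|r(u)|^2\leq O(\varepsilon^6).
\]
In particular, $r(u)=O(\varepsilon^2)$. So as $\varepsilon\to0$, the solutions accumulate only on $Z_0$, and eventually avoid $\partial U$. Moreover, every accumulation point of the vectors $x/\varepsilon$ satisfies $Q\geq cH$ and $\Phi=0$, and therefore does not lie in $\partial D$. Thus for small $\varepsilon$, the compact set of solutions in $\overline U$ with $x/\varepsilon\in\overline D$ is contained in $U_\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Mirroring changes the signs of $e$ and $Q$. So it preserves the slope and negates $\sigma_{\omega,\kappa}$. Since the summands may also be repeated, it is enough to prove $-\sum_i\sigma_{\omega,\kappa}(K_i)\leq2g_t(K)$.

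For the summands with $\Delta_{K_i}(\omega)=0$, let $e_i$, $s_i$ and $w_i$ be as in the introduction, and let $I_\pm=\{i\mid e_i=\pm1\}$. The signature of Milnor's form equals half the jump of the Levine-Tristram signature, up to a sign that does not depend on the knot~\cite{matumoto}. By Lemma~\ref{lem:formal}, there are therefore $c\in\{2,-2\}$ and complex coordinates $x_i$ on $V$ such that, with $y_i=|x_i|^2$,
\[
cH-Q=\sum_{i\in I_+\cup I_-}e_i\,(2y_i-y_i^2/s_i).
\]
Put $v_i=\kappa w_i$. Then $1/s_i\leq1/v_i$, with equality if $w_i<1$. Let $J=\{i\in I_-\mid w_i<1\}$, and write $w(S)=\sum_{i\in S}w_i$. Let $D$ be the polydisc given by $y_i<v_i$ for $i\in I_+$ and $y_i<\rho$ for $i\in I_-$, where $\rho$ is large. We shall estimate the index of $P=\{x\in\partial D\mid Q\geq cH\}$.

Let $k$ be the largest cardinality of a set $S\subset I_+$ with $w(S)\leq w(J)$. As all weights are at most one,
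\[
k\leq w(J)+|I_+|-w(I_+).
\]
Choose $\gamma<1$ so close to $1$ that $\gamma\,w(S)\leq w(J)$ implies $w(S)\leq w(J)$ for all $S\subset I_+$. Consider a point $x\in P$ with $x_i=0$ for all $i\in I_-\setminus J$. It satisfies
\[
\sum_{i\in I_+}y_i\ \leq\ \sum_{i\in I_+}\Bigl(2y_i-\frac{y_i^2}{s_i}\Bigr)\ \leq\ \sum_{i\in J}\Bigl(v_i-\frac{(y_i-v_i)^2}{v_i}\Bigr).
\]
For large $\rho$, this forces $y_i<\rho$ for all $i\in J$. Since $x\in\partial D$, the set $S=\{i\in I_+\mid y_i>\gamma v_i\}$ is not empty. The same inequality gives $\gamma\,w(S)\leq w(J)$. So the vector $x'\in\C^{I_+}$ with entries $x_i'=\max(0,y_i-\gamma v_i)\,x_i$ has at least one and at most $k$ non-zero entries.

Let $M$ be a $k\times|I_+|$ Vandermonde matrix, so that any $k$ of its columns are independent. We have shown that the equivariant map
\[
x\longmapsto\bigl((x_i)_{i\in I_-\setminus J},\,Mx'\bigr)
\]
has no zeros on $P$. Hence $\ind P\leq|I_-\setminus J|+k\leq w(I_-)+|I_+|-w(I_+)$. As $\nu_\omega(K)=|I_+|+|I_-|$, Theorem~\ref{thm:main} gives
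\[
2g_t(K)\geq-\sigma_\omega(K)+\sum_{i\in I_+\cup I_-}e_i(2w_i-1)=-\sum_{i=1}^n\sigma_{\omega,\kappa}(K_i).\qedhere
\]
\end{proof}

Theorem~\ref{thm:exact} follows from Theorem~\ref{thm:additive} and the next lemma.

\begin{lemma}\label{lem:torus}\leavevmode
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item At every root of the Alexander polynomial of a positive torus knot $T_{p,q}$, we have $H^2/Q=pq$.
\item For odd $a,b\geq1$, we have $g_s(T_{2,ab}-a\,T_{2,b})\leq(a-1)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{(i)} The knot $T_{p,q}$ is a regular fibre of a Seifert fibration of $S^3$ in which any two regular fibres have linking number $pq$. A root $\omega$ satisfies $\omega^{pq}=1$, so the flat line bundle defined by $d_\omega$ is pulled back from the base orbifold of the knot complement. By the Gysin sequence, every class in $V$ is represented by the pull-back $z$ of a compactly supported form on that orbifold. Then $\Omega_z$ is the pull-back of a 2-form, say of total mass $\mu$. In other words, it is Poincar\'e dual to an average of regular fibres with total weight $\mu$. Hence $H(z)=\pm pq\,\mu$ and $Q(z)=pq\,\mu^2$.

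\textbf{(ii)} One saddle move transforms the connected sum of $T_{2,k}$ and $T_{2,l}$ into $T_{2,k+l}$. So $a-1$ saddle moves transform $a\,T_{2,b}$ into $T_{2,ab}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
For odd $k$, write $[k]=T_{2,3k}$, so that
\[
L_n=2[n]+(n-1)[2n-1]-[1]-[n(2n-1)].
\]
Take $\omega=e^{\pi i/3}$ and $\kappa=6n$. On the upper half circle, the Alexander polynomial of $[k]$ has simple roots at $e^{\pi il/(3k)}$ for odd $l<3k$, and the signature drops by $2$ at each. So $\sigma^-_\omega([k])=1-k$ and $e=1$, and the slope is $6k$ by Lemma~\ref{lem:torus}(i). Thus
\[
-\tfrac12\,\sigma_{\omega,\kappa}([k])=\frac{k-1}2+\min\Bigl(1,\frac kn\Bigr),
\]
and Theorem~\ref{thm:additive} gives
\[
\widehat g_t(L_n)\geq(n+1)+(n-1)n-\frac1n-\frac{n(2n-1)+1}2=\frac{n+1}2-\frac1n.
\]
On the other hand, in the smooth concordance group,
\begin{align*}
nL_n=\bigl([n]-n[1]\bigr)&+\bigl((2n-1)[n]-[n(2n-1)]\bigr)\\
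&+(n-1)\bigl(n[2n-1]-[n(2n-1)]\bigr).
\end{align*}
Applying Lemma~\ref{lem:torus}(ii) to each bracket, we find
\[
g_s(nL_n)\leq\frac{n-1}2+(n-1)+\frac{(n-1)^2}2=n\Bigl(\frac{n+1}2-\frac1n\Bigr).\qedhere
\]
\end{proof}

\section{Applications and examples}\label{sec:app}
\begin{prop}\label{prop:hom}
For all $\omega$ and $\kappa$, there is a homomorphism from the topological concordance group to $\R$ that is bounded in absolute value by $2g_t$, and agrees with $\sigma_{\omega,\kappa}$ on all knots for which $\omega$ is not a multiple root of the Alexander polynomial.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:additive}, $\sigma_{\omega,\kappa}$ defines a homomorphism on the subgroup generated by these knots, and it is dominated by $2\widehat g_t$. The latter is a seminorm on the rationalised concordance group~\cite{stable}, so the Hahn-Banach theorem provides an extension.
\end{proof}

This extension is not canonical. Theorem~\ref{thm:main} itself, however, applies to roots of any multiplicity, and in particular to prime knots. Here is a case in which the index is easy to estimate.

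\begin{prop}
Let $K$ be a knot such that $Q$ is negative away from zero on a complex subspace $V'\subset V$ of dimension $d$. Then
\[
2\widehat g_t(K)\geq2d-\nu_\omega(K)-\sigma_\omega(K).
\]
\end{prop}
\begin{proof}
Apply Theorem~\ref{thm:main} with $c=0$ and $D$ a ball. The projection $V\to V/V'$ has no zeros on $\{x\in\partial D\mid Q(x)\geq0\}$, so the index of this set is at most $\nu_\omega(K)-d$. By Lemma~\ref{lem:formal}, the knot $nK$ satisfies the hypothesis with $nd$ in place of $d$.
\end{proof}

\begin{example}
The first knot of Theorem~\ref{thm:exact} is
\[
L_3=2\,T_{2,9}+2\,T_{2,15}-T_{2,3}-T_{2,45}.
\]
Adding up the jumps at the points $e^{\pi il/45}$, one finds that its Levine-Tristram signatures take only the values $0$ and $\pm2$ away from the roots. So they give $g_t(3L_3)\geq3$. In fact $g_t(3L_3)=g_s(3L_3)=5$, and the stable 4-genus of $L_3$ is $5/3$.

Taking multiples of the knots $L_n$, every rational number with odd denominator occurs, modulo one, as the stable 4-genus of an alternating knot, in both categories.
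\end{example}

\begin{example}
The weighted signatures are not determined by the algebraic concordance class. Let $G$ be the Gram matrix of the lattice $E_6$, and let $B$ be an element of order nine of its Weyl group. The map $1-B$ has determinant $3$ and sends the dual lattice onto $E_6$. So $S=G(1-B)^{-1}$ is a unimodular integer matrix. It satisfies $S+S^\top=G$ and $S^\top=-SB$. Hence $S$ is the Seifert matrix of a knot $K'$ with Alexander polynomial $t^6-t^3+1$ and signature $6$. The signature of $K'$ rises by $2$ at each of $e^{\pi i/9}$, $e^{5\pi i/9}$ and $e^{7\pi i/9}$.

For any such $K'$, the signature function of
\[
K=T_{2,9}-T_{2,3}+K'
\]
vanishes away from the roots, so $4K$ is algebraically slice~\cite{levine}. But for $\omega=e^{\pi i/3}$ and $\kappa=18$, the weighted signatures of the three summands are $-4$, $2/3$ and $2$. Therefore $\widehat g_t(K)\geq2/3$, and the corresponding homomorphism of Proposition~\ref{prop:hom} does not factor through the algebraic concordance group.
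\end{example}

\end{document}
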